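\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}
\title{Primitive integral solutions to $x^2+y^{3m}=z^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $x^2+y^{3m}=z^{2n}$ has no solution in nonzero coprime integers for any $m\ge2$ and $n\ge3$. The proof uses modular methods, a $3$-adic Chabauty argument on a twist of $X(2p)$ that is uniform in $p$, and quadratic reciprocity for units attached to the $p$-torsion of a Frey curve.
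\end{abstract}
\maketitle

\section{Introduction}

An integer solution of a generalized Fermat equation is \emph{primitive} if its entries have no common factor, and \emph{trivial} if one of them is zero. For fixed exponents whose reciprocals sum to less than $1$ there are finitely many primitive solutions \cite{DG}, but they have been listed for few infinite families of exponents; see \cite{BCDY} for a survey. We add a family with two parameters.

\begin{theorem}\label{T:main}
Let $m\ge2$ and $n\ge3$. Every primitive solution to $x^2+y^{3m}=z^{2n}$ is trivial.
\end{theorem}

In particular, Beal's conjecture holds for $x^{2k}+y^{3m}=z^{2n}$ for all such $m,n$. For even $m$ the theorem follows from Bennett and Chen's solution of $x^2+y^6=z^n$ \cite{BC}. To our knowledge it was not known, for all $n$, for any odd $m$. The equations $x^2+y^{2n}=z^9$ and $x^2+y^{2n}=z^{15}$, in which the two squares are added, are solved in \cite{BCDY}.

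No perfect power is $2$ modulo $4$, so Theorem \ref{T:main} is a consequence of the following analogue of Kraus's theorem on sums of two cubes \cite{Kr}.

\begin{theorem}\label{T:mod4}
Let $n\ge3$ and let $(a,b,c)$ be a nontrivial primitive solution to $a^2+b^3=c^{2n}$. Then $b\equiv2\pmod4$.
\end{theorem}

This class contains the solution $(3,-2,1)$. We do not determine the solutions in it, so $x^2+y^3=z^{2n}$ itself is not completely solved here. Taking $a=(x^3-y^3)/2$ and $b=xy$ does give one more complete result.

\begin{corollary}
For $n\ge3$, every primitive solution to $x^3+y^3=2z^n$ has $|x|=|y|=1$.
\end{corollary}

One may attack these equations one exponent at a time. The equation $x^2+y^3=z^n$ was solved in this way for $n=7$ in \cite{PSS}, for $n=8$ in \cite{Bru}, and for $n=10$ in \cite{Br} and \cite{Si}. At the other extreme, the recently announced proof of Vojta's conjecture (see \cite[\S1.4]{Tu}) would show that Theorem \ref{T:main} has at most finitely many exceptions, without showing that it has none. We make no use of it.

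The modular method for $x^2+y^3=z^p$ is worked out by Freitas, Naskr\k{e}cki and Stoll \cite{FNS}. In our situation it leaves two obstructions. When $4\mid b$, the Frey curve is congruent modulo $p$ to a CM curve of conductor $27$. For $p\equiv2\pmod3$ this is the non-split Cartan case, and the argument of Darmon and Merel \cite{DM} is unavailable because the Frey curve need not have a rational isogeny. When $b$ is odd, a non-CM curve of conductor $96$ survives.

For the first obstruction we use, as Brown does for $p=5$ \cite{Br}, that the $2$-torsion of the Frey curve is constant, so that a solution gives a point on a twist of $X(2p)$. A theorem of Kolyvagin type makes this point proportional to a Heegner point in each eigenspace where the latter is nonzero. Hence certain $3$-adic double integrals vanish, and we exhibit a theta series for which the integral is nonzero. (Rank one theorems enter Chabauty's method in a different way in \cite{DLF}.) For the second obstruction we apply Hilbert reciprocity to modular units evaluated on both curves. Reciprocity was combined with the modular method in \cite{CS} and \cite{Da}, and the idea of reaching every $p$ through a family of symbols indexed by residues modulo $p$ is Terjanian's \cite{Te}. Beyond the results we cite, no computer calculation is needed.

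\section{Modular Methods}\label{S:modular}

Here we reduce Theorem \ref{T:mod4} to two propositions. Fix a nontrivial primitive solution $(a,b,c)$.

\begin{lemma}
Theorem \ref{T:mod4} holds if $n$ is divisible by $3$, $4$, $5$ or $7$.
\end{lemma}

\begin{proof}
The nontrivial primitive solutions to $x^2+y^3=z^N$ have $y=-2$ for $N=6$ (Euler) and for $N=10$ \cite{Br}. The same holds for $N=14$, by the list for $N=7$ in \cite{PSS}. For $N=8$ they have $y=-2$ or $y=-96222$ \cite{Bru}.
\end{proof}

From now on we may thus assume that $n=p\ge11$ is prime. Put
\[
E_{a,b}\colon Y^2=X^3+3bX-2a,\qquad E_0\colon Y^2+Y=X^3 .
\]
Then $j(E_{a,b})=1728b^3/c^{2p}$, while $E_0$ has conductor $27$ and $j(E_0)=0$.

\begin{lemma}\label{L:27}
If $4\mid b$, then $3\nmid c$ and some quadratic twist $E$ of $E_{a,b}$ has $E[2p]\cong E_0[2p]$ as Galois modules.
\end{lemma}

\begin{proof}
The coprime integers $(c^p\pm a)/2$ have product $2(b/2)^3$, so they are $r^3$ and $2s^3$ in some order. Then $\pm(r\sqrt[3]2-s\sqrt[3]4)$ is a root of $X^3+3bX-2a$ for a suitable sign, whence $E_{a,b}[2]\cong E_0[2]$.

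Choose the sign of $a$ so that $a\equiv1\pmod4$. The twist by $-2$ is
\[
E\colon Y^2+Y=X^3+\tfrac{3b}4X+\tfrac{a-1}4,\qquad c_4=-36b,\quad\Delta=-27c^{2p}.
\]
It has good reduction at $2$ and is semistable away from $3$. Its conductor exponent at $3$ is at most $3$.

Suppose that $E[p]$ is reducible. One of its two characters, say $\lambda$, is then unramified outside $3$. If $3\nmid c$, then $v_3(\Delta)=3$ forces the order of $\lambda$ to be divisible by $4$, which is impossible for a character of $(\Z/3^k)^*$. If $3\mid c$, the reduction at $3$ is potentially multiplicative and $\lambda^2=1$. Then $a_2(E)\equiv\pm3\pmod p$, contradicting $|a_2(E)|\le2$.

So $E[p]$ is irreducible. By modularity and level lowering \cite{BCDT,Ri} it arises from the only newform of weight $2$ and level dividing $27$, that is, $E[p]\cong E_0[p]$. Inertia at $3$ therefore acts through a group of order divisible by $4$. This excludes potentially multiplicative reduction, so $3\nmid c$.
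\end{proof}

\begin{proposition}\label{P:inert}
Let $p\ge11$ and $p\equiv2\pmod3$. If $E/\Q$ satisfies $E[2p]\cong E_0[2p]$ and $v_3(j(E))\ge3$, then $j(E)=0$.
\end{proposition}

\begin{proposition}\label{P:odd}
For $p\ge11$ there is no nontrivial primitive solution to $a^2+b^3=c^{2p}$ with $b$ odd.
\end{proposition}

These are proved in Sections \ref{S:twist}--\ref{S:chabauty} and in Section \ref{S:reciprocity}, respectively.

\begin{proof}[Proof of Theorem \ref{T:mod4}]
By Proposition \ref{P:odd} it suffices to exclude $4\mid b$. If $p\equiv2\pmod3$, this follows from Lemma \ref{L:27} and Proposition \ref{P:inert}. If $p\equiv1\pmod3$, the image of Galois on $E[p]$ normalizes a split Cartan subgroup. For $p\ge11$ this forces $E$ to have CM \cite{BPR,BDMTV}. Then $j(E)$ is integral, so $c=\pm1$, and $b=-2$ by Euler's result.
\end{proof}

\section{A twist of $X(2p)$}\label{S:twist}

In this section we attach a point of a modular curve to the curve $E$ of Proposition \ref{P:inert}, and find integrals that vanish at it. Until the end of Section \ref{S:chabauty} we assume $p\equiv2\pmod3$, so that $2$ and $p$ are inert in $K=\Q(\omega)$, where $\omega$ is a primitive cube root of unity. Fix $\Qbar\subset\Qbar_3\cong\C$, and let $v$ be the valuation with $v(3)=1$.

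\subsection{A residue disc}
Let $V$ be the abstract group $E_0(\Qbar)[2p]$, let
\[
G=\Aut(V)/\text{scalars}\cong\GL_2(\F_2)\times\PGL_2(\F_p),
\]
and let $\rho\colon G_\Q\to G$ be the representation given by $E_0$. Let $C\subset G$ be the image of $(\Z[\omega]/2p)^*$, and let $\zeta,\iota\in C$ be the images of $\omega$ and $\sqrt{-3}$. Then $\rho(G_K)\subset C$, and complex conjugation acts on $C$ by inversion. The element $\iota$ has order $2$, so it commutes with $\rho(G_\Q)$.

Let $X/\Q$ be the compactified moduli space of pairs $(E,\phi)$, where $\phi\colon E[2p]\to V$ is a group isomorphism taken up to scalars. It has good reduction at $3$, an action of $G$, and two geometric components, each a copy of $X(2p)$. Call $P\in X(\Qbar)$ \emph{$\rho$-rational} if $\sigma P=\rho(\sigma)^{-1}P$ for all $\sigma\in G_\Q$. A curve $E/\Q$ with $E[2p]\cong E_0[2p]$ gives such a point $P$, and also the point $\iota P$.

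Writing $E$ over $\Qbar$ as $y^2=(x-t)(x-1)(x+1)$, with the roots ordered by $\phi$, defines a function $t$ on $X$ with
\begin{equation}\label{E:j}
j=64(t^2+3)^3/(t^2-1)^2 .
\end{equation}
The group $\GL_2(\F_2)$ acts on $t$ through $t\mapsto-t$ and $s(t)=(t-3)/(t+1)$. We choose $\omega$ so that $\zeta$ acts as $s$. Let $x_0\in X(\overline\F_3)$ be the reduction of $(E_0,\mathrm{id})$, and let $\DD$ be its residue disc. As $t$ is \'etale away from the cusps in characteristic $3$, it identifies $\DD$ with $\{v(t)>0\}$.

\begin{lemma}\label{L:disc}
The disc $\DD$ is stable under $\zeta$. If $P$ is $\rho$-rational, then $P$ or $\iota P$ lies in $\DD$.
\end{lemma}

\begin{proof}
The stabilizer of $x_0$ is $\Sigma=\Aut(\bar E_0)/\pm1\cong S_3$, where $\bar E_0$ is the supersingular curve in characteristic $3$. It contains $\zeta$ and injects into each factor of $G$. The image under $\rho$ of inertia at $3$ fixes the reduction of every $\rho$-rational point. It surjects onto $\GL_2(\F_2)$, because $\Q(\omega,\sqrt[3]2)$ is totally ramified at $3$. So it equals $\Sigma$.

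Ordinary points and cusps have abelian stabilizers, and the supersingular points form one $G$-orbit. The fixed points of $\Sigma$ are therefore $N_G(\Sigma)x_0$. Every automorphism of $S_3$ is inner, so $N_G(\Sigma)$ is the product of $\Sigma$ and its centralizer. The centralizer of $\zeta$ is $C$, which the involutions of $\Sigma$ invert. Hence the centralizer of $\Sigma$ is $C[2]=\{1,\iota\}$.
\end{proof}

\subsection{Heegner points}
We use Nekov\'a\v r's form of Kolyvagin's theorem, which needs no Heegner hypothesis.

\begin{theorem}[{\cite[Theorem 3.2]{Ne}}]\label{T:nekovar}
Let $f$ be a non-CM newform of weight $2$ and trivial character, with abelian variety $A_f$. Map $X$ to $A_f$ through its Jacobian, over $\Q$, with the cusps going to torsion points. Let $y$ be the image of a point with CM by an order of $K$, and let $\chi$ be a finite order character of $G_K$. If $y$ has nonzero component in the $(f,\chi)$-eigenspace of $A_f(\Qbar)\otimes\C$, then that eigenspace has dimension $1$.
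\end{theorem}

Let $J$ be the Jacobian of $X$, and decompose $S=H^0(X_\C,\Omega^1)=\bigoplus_fS_f$ under the Hecke operators $T_r$, $r\nmid2p$. The newforms $f$ that occur have trivial character. For $\Omega\in S\otimes S$, $3$-adic integration gives a bilinear form $\langle D,D'\rangle=\int_D\int_{D'}\Omega$ on $J(\Qbar)\otimes\C$.

\begin{definition}
A form $\Omega\in S\otimes S$ is \emph{admissible} if it is antisymmetric, is invariant under the diagonal action of $C$, and lies in the sum of the spaces $S_f\otimes S_f$ with $f$ non-CM.
\end{definition}

\begin{proposition}\label{P:vanish}
Let $P$ and $P_1$ be $\rho$-rational, and suppose that $P_1$ has CM by an order of $K$. Then for every admissible $\Omega$,
\[
\int_P^{\zeta P}\int_{P_1}^{\zeta P_1}\Omega=0 .
\]
\end{proposition}

\begin{proof}
Let $x,y\in J(\Qbar)\otimes\C$ be the classes of $P$ and $P_1$, each minus a cusp on its component. By Manin--Drinfeld the choice of cusp does not matter. Decompose $x=\sum x_{f,\xi}$ and $y=\sum y_{f,\xi}$ according to newforms $f$ and characters $\xi$ of $C$. Only non-CM $f$ will matter.

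The $f$-part of $J(\Qbar)\otimes\C$ is $W_f\otimes(A_f(\Qbar)\otimes\C)_f$, where $G$ acts on the first factor and Galois on the second. Here $W_f$ is the space of vectors of our level in the automorphic representation of $f$. A character of a non-split torus occurs at most once in an irreducible smooth representation of $\GL_2(\Q_\ell)$. Applying this at $\ell=2$ and $\ell=p$, we see that $\xi$ occurs at most once in $W_f$. Now $G_K$ acts on both $x_{f,\xi}$ and $y_{f,\xi}$ by $\xi^{-1}\circ\rho$. So if $y_{f,\xi}\ne0$, Theorem \ref{T:nekovar} gives $x_{f,\xi}=c_{f,\xi}\,y_{f,\xi}$ for some $c_{f,\xi}\in\C$. Otherwise put $c_{f,\xi}=0$.

If $\sigma\in G_\Q$ is complex conjugation, the $\C$-linear operator $\rho(\sigma)\sigma$ fixes $x$ and $y$ and exchanges $\xi$ with $\xi^{-1}$. Thus $y_{f,\xi}$ and $y_{f,\xi^{-1}}$ vanish together, and $c_{f,\xi}=c_{f,\xi^{-1}}$. Since $\Omega$ pairs $(f,\xi)$ only with $(f,\xi^{-1})$, the integral equals
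\[
\sum_{f,\xi}\bigl(2-\xi(\zeta)-\xi(\zeta)^{-1}\bigr)\,c_{f,\xi}\,\langle y_{f,\xi},y_{f,\xi^{-1}}\rangle .
\]
By antisymmetry this sum changes sign under $\xi\mapsto\xi^{-1}$.
\end{proof}

\section{A theta series}\label{S:theta}

To use Proposition \ref{P:vanish} we need an admissible form whose expansion on $\DD\times\DD$ is known for every $p$.

\begin{proposition}\label{P:form}
There is an admissible $\Omega$ whose expansion $\sum a_{i,k}t^it'^k\,dt\,dt'$ on $\DD\times\DD$ has the following properties:
\begin{enumerate}
\item $v(a_{i,k})\ge0$, and $a_{i,k}=0$ if $i+k$ is even or less than $7$;
\item $v(a_{0,7})=0$;
\item $a_{2,5}$, $a_{1,8}$ and $a_{0,11}$ have positive valuation.
\end{enumerate}
\end{proposition}

We build $\Omega$ from quaternionic theta series, of the kind used by Yoshida \cite{Yo}.

\subsection{Construction}
Let $\OO$ be the ring of Hurwitz quaternions, with norm $N$ and trace $\Tr$. For $u\in\OO/p$ with $Nu=-1$, put
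\[
L_u=\{(\alpha,\beta)\in\OO^2:\beta\equiv\alpha u\bmod p\}.
\]
This is a left $\OO$-module. The Hermitian form $(\alpha\bar\alpha'+\beta\bar\beta')/p$ is $\OO$-valued on $L_u$, and it is unimodular because $[\OO^2:L_u]=p^4$. Let $\epsilon(m)\in\{0,1\}$ be the parity of $m$. With $q=e^{\pi i\tau/p}$ and $q'=e^{\pi i\tau'/p}$, define
\[
F_u(\tau,\tau')=\frac1{24}\sum_{(\alpha,\beta)\in L_u}\bigl(\epsilon(N\alpha)-\epsilon(N\beta)\bigr)q^{N\alpha}q'^{N\beta}=\sum_{m,n}c_u(m,n)q^mq'^n .
\]
The $24$ units act freely on nonzero vectors, so $c_u(m,n)\in\Z$. Clearly $F_{-u}=F_u$ and $F_u(\tau',\tau)=-F_{u^{-1}}(\tau,\tau')$. Moreover $F_u$ is a linear combination of products of the series
\[
\theta_b^e(\tau)=\sum_{\alpha\equiv b\ (p),\ N\alpha\equiv e\ (2)}q^{N\alpha}\qquad(b\in\OO/p,\ e\in\{0,1\}),
\]
which have weight $2$ on $\Gamma(2p)$. Let $\sgn$ be the sign character of $\GL_2(\F_2)\cong S_3$.

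\begin{lemma}\label{L:theta}
Under the diagonal action of $\SL_2(\Z)$, $F_u$ has weight $(2,2)$ and character $\sgn$. Any difference $F_u-F_{u'}$ is cuspidal in both variables.
\end{lemma}

\begin{proof}
The lattice $(1+i)L_u$ with quadratic form $(N\alpha+N\beta)/2p$ is even, and its dual is $L_u$. Its discriminant form is the sum of two copies of $\OO/(1+i)=\F_4$. By Poisson summation, the theta series of its cosets transform by the Weil representation of this form. On one copy, the indicator functions of $\{0\}$ and $\F_4^*$ span a stable plane, on which both standard generators of $\SL_2(\Z)$ have determinant $-1$. The weight function in $F_u$ spans the exterior square of this plane. This proves the first claim.

The terms with $\alpha=0$ or $\beta=0$ do not depend on $u$. So $F_u-F_{u'}$ has no constant term at $\infty$ in either variable, and the first claim carries this to every cusp.
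\end{proof}

For $d\in\F_p^*$, let $\infty_d$ be the cusp of $X$ given by the Tate curve with parameter $q^{2p}$, with the basis $(-1,q^p)$ of its $2$-torsion and the basis $(e^{2\pi id/p},q^2)$ of its $p$-torsion. Let $X^0$ be the component of $\infty_1$. Its stabilizer in $G$ is the image of $\SL_2(\Z)$. Hence $(\pi i)^2F_u\,d\tau\,d\tau'$ extends uniquely from $X^0\times X^0$ to a form $\Omega_u$ on $X\times X$ that transforms under the diagonal $G$ by $\sgn$ and is zero on the two off-diagonal components.

The expansion of $\Omega_u$ at $(\infty_d,\infty_{d'})$ is $F_{\lambda u}$ if $d/d'=\lambda^2$, and is zero if $d/d'$ is a nonsquare. For $d=d'$ this is invariance under diagonal matrices. Moving one cusp within its component multiplies the indices $b$ of the corresponding $\theta_b^e$ by $\lambda^{\pm1}$. The exponent is fixed by invariance under unipotent matrices, which requires $dm+d'n\equiv0\pmod p$ for the terms $q^mq'^n$ that occur.

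\begin{lemma}\label{L:hecke}
The form $\Omega_u-\Omega_{u'}$ lies in the sum of the spaces $S_f\otimes S_f$ with $f$ non-CM.
\end{lemma}

\begin{proof}
Let $r\nmid2p$ be prime. The quotients of the Tate curve give the formula
\[
a_m(T_rF;\infty_d)=a_{rm}(F;\infty_{d/r})+r\,a_{m/r}(F;\infty_{dr}).
\]
At $(\infty_d,\infty_{d'})$, the forms $(T_r\otimes1)\Omega_u$ and $(1\otimes T_r)\Omega_u$ both vanish unless $d/(rd')$ is a square $\lambda^2$. In that case their coefficients of $q^mq'^n$ are
\[
c_{\lambda u}(rm,n)+r\,c_{r\lambda u}(m/r,n)\quad\text{and}\quad c_{r\lambda u}(m,rn)+r\,c_{\lambda u}(m,n/r).
\]
A quaternion of norm divisible by $r$ has, up to units, exactly one left divisor of norm $r$, unless it lies in $r\OO$, when it has $r+1$. So the two coefficients count triples $(\gamma,\alpha,\beta)$ of norms $(r,m,n)$, each with weight $(\epsilon(m)-\epsilon(n))/24^2$, subject to $\beta\equiv\lambda\gamma\alpha u$ and to $\gamma\beta\equiv r\lambda\alpha u$ respectively. The substitution $\gamma\mapsto\bar\gamma$ shows that they agree. Thus $\Omega_u-\Omega_{u'}\in\bigoplus_fS_f\otimes S_f$.

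This form is the sum of its parts with $(m,n)$ of parity (odd, even) and (even, odd). Taking these parts commutes with the $T_r$. In each part, the factors with even exponents lie in the span of the $\theta_b^0$, and so have level $\Gamma_0(2)$ at $2$. The operator $U_2\colon\sum a_mq^{2m}\mapsto\sum a_{2m}q^{2m}$ sends $\theta^0_b$ to $\theta^0_{(1+i)^{-1}b}$, so it has finite order on that span. On cusp forms that are old at $2$, its eigenvalues have absolute value $\sqrt2$. Hence $2$ exactly divides the level of every $f$ that occurs, and such an $f$ has no CM.
\end{proof}

\subsection{The leading coefficient}
Write $e^{\pi i\tau}=Qe^x$ and $e^{\pi i\tau'}=Qe^{-x}$, so that the diagonal is $x=0$.

\begin{lemma}\label{L:lead}
There are $u,u'$ such that $F_u-F_{u'}=(\kappa x^7+O(x^9))Q^3+O(Q^5)$ with $v(\kappa)=0$.
\end{lemma}

\begin{proof}
Since $p\ge11$, we can choose $\alpha_1,\beta_1\in\OO$ of norms $9$ and $p-9$. Put $u=\alpha_1^{-1}\beta_1$. Then $(\alpha_1,\beta_1)$ is a unit vector of $L_u$. As $\OO$ is Euclidean, its orthogonal complement is generated by a unit vector $(\alpha_2,\beta_2)$. Orthogonality gives $N\alpha_2=p-9$ and $N\beta_2=9$. Put $w=\alpha_1\bar\alpha_2$ and $\mu=(18-p)/p$. For $(\alpha,\beta)=x_1(\alpha_1,\beta_1)+x_2(\alpha_2,\beta_2)$ we have
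\[
q^{N\alpha}q'^{N\beta}=Q^{Nx_1+Nx_2}\exp\Bigl(\mu(Nx_1-Nx_2)x+\tfrac2p\Tr(x_1w\bar x_2)x\Bigr),
\]
and $N\alpha\equiv Nx_1$, $N\beta\equiv Nx_2\pmod 2$. There are $24$, $24$ and $96$ quaternions of norms $1$, $2$ and $3$. Therefore
\[
F_u=2\sinh(\mu x)\,Q+\Bigl(8\sinh(3\mu x)-2\sinh(\mu x)\sum_{N\gamma=2}e^{2\Tr(w\bar\gamma)x/p}\Bigr)Q^3+O(Q^5).
\]
Let $w_1,\dots,w_4$ be the coordinates of $w$ and put $s_k=\sum w_i^k$, so that $s_2=9(p-9)$. The numbers $\Tr(w\bar\gamma)$ are $2(\pm w_i\pm w_j)$ for $i<j$. Their odd power sums vanish, and those of degrees $2$, $4$, $6$ are
\[
48s_2,\qquad192s_2^2,\qquad768(5s_2s_4-4s_6).
\]

Define $u$ using $\alpha_1=3$, and $u'$ using $\alpha_1=1+2i+2j$. For $u$ we have $3\mid w$, so $5s_2s_4-4s_6\equiv0\pmod9$. For $u'$ we have $3\nmid w$, since $3\nmid N\alpha_2$. As $3\mid s_2$, exactly three coordinates of $w$ are then $3$-adic units, so $s_6\equiv3$ and $5s_2s_4-4s_6\equiv-12\pmod9$. The difference $\delta$ of the two values thus has $v(\delta)=1$, and
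\[
\kappa=-2\mu\,(2/p)^6\cdot768\,\delta/6!
\]
is a $3$-adic unit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:form}]
Take $u,u'$ from Lemma \ref{L:lead}, and let $\Omega$ be $\Omega_u-\Omega_{u'}$ minus its transpose. It is admissible by Lemmas \ref{L:theta} and \ref{L:hecke}, since $\sgn$ is trivial on $C$. By the $q$-expansion principle $v(a_{i,k})\ge0$.

Put
\[
\Pi=(1-t^2)(1-t'^2),\qquad\Omega^*=\frac{(t'-t)^7}{\Pi^3}\,dt\,dt',\qquad H=\frac{(t'-t)^2(tt'+3)}\Pi .
\]
Let $e=(1+t)(1+t')$. Applying $s$ to both variables multiplies $t'-t$ and $tt'+3$ by $4/e$, multiplies $dt\,dt'$ by $(4/e)^2$, and multiplies $\Pi$ by $(4/e)^3$. So $H$ is invariant under $\GL_2(\F_2)$, and $\Omega^*$ has character $\sgn$. We may normalize $t$ to have its pole at $\infty$, where $t\sim\pm e^{-\pi i\tau}/8$. Then $H=4\sinh^2x+O(Q)$, and the expansion of $\Omega^*$ begins with $\pm2^{16}Q^3\sinh^7x$.

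Consider a holomorphic antisymmetric function of $(\tau,\tau')$, of weight $(2,2)$ and character $\sgn$, which is $O(Q^3)$. Its order $k$ along the diagonal is odd. Its leading Taylor coefficient there is a modular form of weight $4+2k$ and character $\sgn$, and is $O(Q^3)$. It is therefore $\eta^{36}$ times a form of level $1$ and weight $2k-14$. So $k\ge7$, and for $k=7,9,11$ the coefficient lies in a space of dimension $1$. Subtracting multiples of $\Omega^*$, $\Omega^*H$ and $\Omega^*H^2$ in turn, we obtain on $\DD\times\DD$
\[
\Omega=\Omega^*\bigl(c_0+c_1H+c_2H^2+(t'-t)^6R(t,t')\bigr)
\]
with $c_0=\pm2^{-15}\kappa$ a unit. (By $G$-equivariance it does not matter which component contains $\DD$.)

The quotient $\Omega/\Omega^*$ has integral coefficients. Since $t^2+3$ is a primitive polynomial, dividing by powers of $t'-t$ and restricting to the diagonal shows successively that $c_1$, $c_2$ and $R$ are integral. The involution of $\Sigma$ acting by $t\mapsto-t$ negates $\Omega$, so $a_{i,k}=0$ for $i+k$ even. This proves (1) and (2).

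Modulo the maximal ideal, $\Pi^3\equiv(1-t^6)(1-t'^6)$, and $H$ is a multiple of $tt'(t'-t)^2$. So $\Omega$ is congruent to $c_0(t'-t)^7dt\,dt'$, plus terms of degree at least $11$ divisible by $tt'$, plus terms of degree at least $13$. As $3\mid\binom72$, (3) follows.
\end{proof}

\section{Chabauty at 3}\label{S:chabauty}

We now show that the integral of Proposition \ref{P:vanish} has a single dominant term.

\begin{proof}[Proof of Proposition \ref{P:inert}]
Suppose that $j(E)\ne0$. The curve $E_1\colon Y^2+Y=X^3-30X+63$ is $3$-isogenous to $E_0$ over $\Q$ and has $j(E_1)=-2^{15}\cdot3\cdot5^3$. By Lemma \ref{L:disc}, $E$ and $E_1$ give $\rho$-rational points of $\DD$, with coordinates $t$ and $t_1$. By \eqref{E:j},
\[
v(t)\ge\tfrac12,\qquad t^2+3\ne0,\qquad v(t_1)=\tfrac16 .
\]
Propositions \ref{P:vanish} and \ref{P:form} give
\begin{equation}\label{E:sum}
\sum_{i,k}a_{i,k}I_iJ_k=0,\qquad I_i=\int_t^{s(t)}z^i\,dz,\quad J_k=\int_{t_1}^{s(t_1)}z^k\,dz .
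\end{equation}

Put $\delta=s(t)-t=-(t^2+3)/(t+1)$, so that $\delta\ne0$ and $v(\delta)\ge1$. We have $I_0=\delta$. From $I_i=\sum_l\binom ilt^{i-l}\delta^{l+1}/(l+1)$ and $v(l+1)\le l/2$ we get $v(I_i)\ge v(\delta)+i/2$.

Next, $s(t_1)=t_1(1+\varepsilon)$ with $v(\varepsilon)=1/6$, so $J_k=t_1^{k+1}\bigl((1+\varepsilon)^{k+1}-1\bigr)/(k+1)$. Since $v((1+\varepsilon)^3-1)=1/2$, this gives
\[
v(J_k)=\tfrac{k+2}6\ \text{ if }3\nmid k+1,\qquad v(J_k)\ge\tfrac{k-2}6\ \text{ if }3\mid k+1 .
\]

The term $(i,k)=(0,7)$ of \eqref{E:sum} has valuation exactly $v(\delta)+3/2$. Any other term with $3\nmid k+1$ has valuation at least $v(\delta)+(3i+k+2)/6$, which is larger because $i+k\ge7$. A term with $3\mid k+1$ has valuation at least $v(a_{i,k})+v(\delta)+(3i+k-2)/6$, which is larger if $3i+k>11$. As $i+k$ is odd and at least $7$, only $(0,11)$, $(1,8)$ and $(2,5)$ remain. These have $3i+k=11$ and $v(a_{i,k})>0$. So the sum is nonzero, a contradiction.
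\end{proof}

\section{Quadratic Reciprocity}\label{S:reciprocity}

It remains to prove Proposition \ref{P:odd}. In this section $p\ge11$ is any prime and $b$ is odd.

\subsection{A curve of conductor 96}
The coprime odd integers $c^p\pm a$ are cubes $(A\pm B)^3$. Here $A,B$ are nonzero, coprime and of opposite parity, and
\[
a=B(3A^2+B^2),\qquad c^p=A(A^2+3B^2).
\]
If $3\nmid A$, then $A=g^p$ and $A^2+3B^2=h^p$, so $h^p+(-g^2)^p=3B^2$. But $x^p+y^p=3z^2$ has no solution in nonzero pairwise coprime integers \cite[Theorem 1.1]{BS}. Hence $A=3^{p-1}g^p$ and $A^2+3B^2=3h^p$, that is,
\begin{equation}\label{E:ppt}
B^2+3^{2p-3}g^{2p}=h^p .
\end{equation}
The Frey curve of this equation is a quadratic twist of $E_{a,b}$, namely
\[
E\colon Y^2=X(X^2+2BX+h^p),\qquad\Delta=-2^6\,3^{2p-3}(gh)^{2p}.
\]
It is semistable at all odd primes. By \cite[\S\S2--3]{BS}, a solution of \eqref{E:ppt} gives a weight $2$ newform of level $6$ if $g$ is even, and there is none. So $g$ is odd, $B$ is even and $h\equiv3\pmod4$. In this case the same reference shows that $E[p]$ is irreducible and arises from level $96$. The two newforms of that level belong to the curves
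\[
E'\colon Y^2=X(X\pm1)(X\pm3),\qquad\Delta'=2^63^2,
\]
with equal signs. Fix a Galois isomorphism $\phi\colon E[p]\to E'[p]$.

Our first lemma uses the method of \cite{CS,Da}.

\begin{lemma}\label{L:mod12}
We have $p\equiv\pm1\pmod{12}$.
\end{lemma}

\begin{proof}
One has $a_7(E')=\pm4$. As $\pm8\not\equiv\pm4\pmod p$, the curve $E$ has good reduction at $7$, and then $a_7(E)=\pm4$ by Hasse's bound. Put $d=9g^2$. By \eqref{E:ppt}, $(h/d)^p\equiv-1+B^2/d^p\pmod7$, so $(h/d)^p$ is $-1$, $1$ or $3$ modulo $7$. In the first two cases $E$ reduces to a twist of $Y^2=X^3+X$ or of $Y^2=X(X-1)(X-4)$, and $a_7(E)=0$. So $(h/d)^p\equiv3$, and $h/d\equiv3$ or $5$ according as $p\equiv1$ or $2\pmod3$. Therefore the Hilbert symbol $(h+d,-21)_7$ equals $\bigl(\frac p3\bigr)$.

By \eqref{E:ppt}, $h^p+d^p=B^2+21(2\cdot3^{p-2}g^p)^2$. So $-21$ is a square modulo every prime $\ell\nmid42$ dividing $h+d$. Also $h+d$ is positive and is $1$ modulo $3$. Finally $(h^p+d^p)/(h+d)\equiv p\pmod4$, so $(h+d,-21)_2=\bigl(\frac{-1}p\bigr)$. The product formula gives $\bigl(\frac p3\bigr)=\bigl(\frac{-1}p\bigr)$.
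\end{proof}

\subsection{The prime 2}
From now on $v$ is the valuation of $\Qbar_2$ with $v(2)=1$. Both curves have $v(j)=6$, and hence potentially supersingular reduction $\bar E\colon y^2+y=x^3$. Inertia acts through a subgroup of $\Aut(\bar E)$. This subgroup is nonabelian since the conductor exponent $5$ is odd, and has order prime to $3$ since $3\mid v(\Delta)$. It is therefore the quaternion group $Q_8$. Let $L/\Q_2^{\mathrm{ur}}$ be the quartic extension cut out by $Q_8/\pm1$.

\begin{lemma}\label{L:B}
We have $B\equiv2\pmod4$, and $v(j(E)-j(E'))=10$.
\end{lemma}

\begin{proof}
The Weil group acts on the torsion of either curve through $\OO[1/2]^*$, where $\OO=\operatorname{End}\bar E$. The group $\OO[1/2]^*/\Z[1/2]^*\cong S_4$ embeds in $\PGL_2(\F_\ell)$ for every odd prime $\ell$. So the projective mod $\ell$ representation of $G_{\Q_2}$ has the same kernel for $\ell=3$ as for $\ell=p$. Hence the $3$-division polynomials of $E$ and $E'$ have the same splitting field over $\Q_2$.

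For $E_{a,b}$ this polynomial is $X^4+6bX^2-8aX-3b^2$. It has a factorization $(X^2+\lambda X+\cdots)(X^2-\lambda X+\cdots)$ with $\lambda^2=4(r-b)$, where $r\in\Z_2$ and $r^3=a^2+b^3$. Modulo squares, $\lambda^2$ equals $d=r^2+rb+b^2\equiv3+a^2\pmod8$. The discriminant is $-3$ times a square. So the Galois group is dihedral of order $8$, and its cyclic subgroup of order $4$ fixes $\Q_2(\sqrt{-3d})$. The splitting field thus determines $a^2$ modulo $8$. Since $E'$ is a twist of $E_{10,-7}$, we get $a\equiv2\pmod4$, and so $B\equiv2\pmod4$.

It follows that $j(E)-1728=-1728a^2/c^{2p}$ is $2^8$ times a unit congruent to $5$ modulo $8$. On the other hand $j(E')-1728=2^8\cdot25/9$.
\end{proof}

Let $W=W(\overline\F_2)$. The universal deformation of $\bar E$ over $W[[t]]$ is
\[
\mathcal E_t\colon y^2+txy+y=x^3,\qquad j(t)=t^3(t^3-24)^3/(t^3-27).
\]
The group $\Aut(\bar E)/\pm1\cong A_4$ acts by isometries on $\{v(t)>0\}$, and its orbits are the fibres of $j$. One element of order $3$ is $t\mapsto\omega t$. Each $\gamma\in Q_8$ acts by a series $\gamma t\equiv t\pmod{(2,t^2)}$. An isomorphism $E\cong\mathcal E_t$ over $\Qbar_2$ identifies $E[p]$ with $\bar E[p]$ by reduction. An element $\sigma$ of inertia then acts on $E[p]$ through some $\gamma_\sigma\in Q_8$, and we normalize the action on the disc so that $\sigma t=\gamma_\sigma t$. In particular $t\in L$.

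\begin{lemma}\label{L:normal}
After scaling $\phi$, there are isomorphisms $E\cong\mathcal E_t$ and $E'\cong\mathcal E_{t'}$, with $v(t)=v(t')=\frac12$ and $v(t-t')\ge1$, under which $\phi$ is the identity of $\bar E[p]$. In particular $\phi$ preserves the Weil pairing.
\end{lemma}

\begin{proof}
Since $v(j)=6$, all choices of $t,t'$ have valuation $\frac12$. Fix $t'$. We have
\[
j'(t)^2=81t^4(t^3-24)^4(j(t)-1728)/(t^3-27)^3,
\]
so $\sum_{\gamma\ne1}v(t'-\gamma t')=v(j'(t'))=8$, the sum being over $A_4$. The eight elements of order $3$ contribute $\frac12$ each. The three involutions contribute at least $1$ each, and hence at most $2$ each.

Choose $t$ nearest to $t'$, and put $d=v(t-t')$. Then $10=\sum_\gamma v(t-\gamma t')\le d+8$, so $d\ge2$. For $\sigma$ in inertia, both $\sigma(t-t')=\gamma_\sigma t-\gamma'_\sigma t'$ and $\gamma_\sigma t-\gamma_\sigma t'$ differ from $t-t'$ by an element of valuation greater than $d$. (For the first, use that $L/\Q_2^{\mathrm{ur}}$ is totally wild.) So $v(\gamma_\sigma t'-\gamma'_\sigma t')>2$, and $\gamma'_\sigma=\pm\gamma_\sigma$.

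Thus $\phi$, viewed as an automorphism of $\bar E[p]$, commutes with $Q_8$ up to sign. This means that $\phi\in\F_p^*Q_8$. Scale $\phi$, and change the isomorphism $E\cong\mathcal E_t$ by an element of $Q_8$. The latter preserves $v(t-t')\ge1$.
\end{proof}

\subsection{The reciprocity relation}
For $i\in\F_p^*$, let $e(i)\in\F_2$ be $0$ or $1$ according as the least positive residue of $i$ is below or above $p/2$. For $m\in\F_p^*$ define, in $\F_2$,
\[
R(m)=\sum_{p/4<i<p/2}e(mi),\qquad D(m)=R(m)+R(3m/2).
\]

\begin{proposition}\label{P:relation}
The number $-6$ is a square modulo $p$, and $D(mk^2)=D(m)$ for all $m,k\in\F_p^*$.
\end{proposition}

\begin{proof}
Fix $k$ and $m$. Let $F$ be the \'etale $\Q$-algebra of Galois equivariant functions $(E[p]\smallsetminus0)/\pm1\to\Qbar$. For a Weierstrass model put $\psi=2y+a_1x+a_3$. The ratio $u(P)=\psi(kP)/\psi(P)$ is even in $P$ and independent of the model. Let $u'$ be the same function on $E'$. Then
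\[
w_1(P)=u(P)/u'(\phi P),\qquad w_2(P)=u'(m\phi P)
\]
lie in $F^*$. We add up their Hilbert symbols, written additively, over the places of $F$. Put
\[
f(i)=e(i)+e(ki),\qquad S(m)=\sum_{i\in\F_p^*/\pm1}f(i)f(mi),\qquad T(m)=S(m)+S(2m).
\]
The function $f$ is even, and $S(m)=S(-m)=S(1/m)$.

We will use the following on a Tate curve with parameter $q$, in odd residue characteristic. If $0<i<p$ and $z^p=q^i$, then up to a principal unit
\begin{equation}\label{E:tate}
\psi(z)=z\quad(i<p/2),\qquad\psi(z)=-q/z\quad(i>p/2).
\end{equation}
At the points of $\mu_p$, the ratio $u$ is a unit.

\smallskip
\emph{Primes $\ell\ge5$.} At a prime of good reduction $u$ is a unit. This includes $\ell=p$, since $\psi(kP)$ and $\psi(P)$ have equal valuation for $P$ in the formal group. At a multiplicative prime of $E$ we have $2p\mid v_\ell(q)$, so $u$ has even valuation by \eqref{E:tate}. All these symbols vanish.

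\smallskip
\emph{The prime $2$.} The group $Q_8/\pm1$ acts freely on $(E[p]\smallsetminus0)/\pm1$. So every completion of $F$ above $2$ is a subfield of $L$ with ramification index $4$. Let $\pi$ be a uniformizer of $L$, and let $U^i$ be the group of units congruent to $1$ modulo $\pi^i$. Squaring maps $U^1/U^2$ bijectively to $U^2/U^3$, and $U^2/U^3$ bijectively to $U^4/U^5$. After division by a square, $x\in U^4$ therefore becomes $1+\tilde x$ with $\tilde x\in(\pi^5)$ well defined modulo $\pi^6$. Likewise $y\in U^2$ becomes $1+\tilde y$ with $\tilde y\in(\pi^3)$ well defined modulo $\pi^4$. Explicitly, $\tilde x$ and $\tilde y$ are the terms in $\pi^5$ and $\pi^3$ of the Teichm\"uller expansions.

In a $2$-adic field of ramification index $4$, the Hilbert symbol vanishes on $U^i\times U^j$ for $i+j>8$. On $U^5\times U^3$ it is given by $(1+\tilde x,1+\tilde y)=\Tr(\tilde x\tilde y/4)$, the trace being from the residue field to $\F_2$ \cite[Ch.~VII, \S4]{FV}. Hence the sum of our symbols above $2$ is the sum of the residues of $\tilde w_1(P)\tilde w_2(P)/4$, with $P$ running over the $Q_8$-orbits of $\bar E[p]\smallsetminus0$.

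On $\mathcal E_t$ we have $\psi=1+tx+2y$. So $u(P)\in W[[t]]$ satisfies
\[
u(P)\equiv1+\nu(P)t\pmod{(2,t^2)},
\]
where $\nu(P)=x(kP)-x(P)$ is computed on $\bar E$. By Lemma \ref{L:normal},
\[
w_1(P)\equiv1+\nu(P)(t-t')\pmod{\pi^6},\qquad w_2(P)\equiv1+\nu(mP)t'\pmod{\pi^4},
\]
with Teichm\"uller lifts understood. The sum is thus a constant times $\sum_P\nu(P)\nu(mP)$. The automorphism $(x,y)\mapsto(\omega x,y)$ of $\bar E$ permutes the $Q_8$-orbits and multiplies each term by $\omega^2$. So the sum is $0$.

\smallskip
\emph{The prime $3$.} The Tate parameters satisfy $v_3(q)\equiv-3\pmod{2p}$ and $v_3(q')=2$. Moreover $q'$ is a square in $\Q_3$, because $\Delta'$ is. Let $\phi$ act by $\beta'$ on $\mu_p$ and by $\beta$ on the quotient $\Z/p$. The Weil pairing gives $\beta\beta'=1$. Commuting with inertia gives $-3\beta'=2\beta$, as in \cite{KO}. Hence
\begin{equation}\label{E:beta}
\beta^2=-3/2,
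\end{equation}
which proves the first claim.

The places given by points of $\mu_p$ contribute nothing. The other places are indexed by $i\in\F_p^*/\pm1$, and are totally ramified of degree $p$. At such a place, \eqref{E:tate} shows that $w_2$ is $(-1)^{f(m\beta i)}$ times a square. It also shows that the valuation of $w_1$ has the parity of $|i|+|ki|$, where $|i|\in(0,p/2)$ represents $\pm i$. Since $|i|\equiv e(i)+e(i/2)\pmod2$, this parity is $f(i)+f(i/2)$. As $-1$ is not a square in $\F_3$, the total contribution is
\[
\sum_i\bigl(f(i)+f(i/2)\bigr)f(m\beta i)=T(\beta m).
\]

\smallskip
\emph{The real places.} Let $\varpi_+$ and $\varpi_-$ generate the real and the imaginary periods of $E$, and define $\varpi'_\pm$ likewise for $E'$. The real places of $F$ are given by the multiples $i\varpi_\pm/p$ with $i\in\F_p^*/\pm1$. There $\psi=\wp'$, so $u$ has sign $(-1)^{f(i)}$. Write $\phi(\varpi_\pm/p)=\alpha_\pm\varpi'_\pm/p$. The two families of places contribute $S(\alpha_\pm m)+S(m)$, for a total of $S(\alpha_+m)+S(\alpha_-m)$. Since $\Delta<0<\Delta'$, the periods $\varpi_\pm$ span a sublattice of index $2$, while the $\varpi'_\pm$ form a basis. The Weil pairing therefore gives $\alpha_+\alpha_-=\pm2$.

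\smallskip
Hilbert reciprocity now reads
\[
S(\alpha_+m)+S(\alpha_-m)=T(\beta m)\qquad(m\in\F_p^*).
\]
Replacing $m$ by $1/(2m)$ fixes the left side and turns the right side into $T(m/\beta)$. By \eqref{E:beta} it follows that $T(3m/2)=T(m)$ for all $m$. Finally,
\[
T(m)=\sum_i(|i|+|ki|)f(mi)=\sum_i|i|\bigl(e(mki)+e(mi/k)\bigr)=R(2mk)+R(2m/k).
\]
In the last step we replaced $i$ by $2i$, and used that $|2i|$ is odd exactly when $|i|>p/4$. Thus $D(2mk)=D(2m/k)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:odd}]
By Lemma \ref{L:mod12} and Proposition \ref{P:relation}, $p\equiv1$ or $11\pmod{24}$. For a positive even integer $m$ prime to $p$, $R(m)$ counts modulo $2$ the fractions $i/p$ in the intervals $\bigl(\frac l{2m},\frac{l+1}{2m}\bigr)$ with $l$ odd and $m/2\le l<m$.

Let $p=24r+11$. The intervals $(\frac38,\frac12)$, $(\frac14,\frac13)$ and $(\frac5{12},\frac12)$ contain $3r+1$, $2r+1$ and $2r+1$ such fractions. So $D(4)=R(4)+R(6)=r+1$. On the other hand $R(1)=0$, and $R(3/2)$ counts the even $i\in(p/3,p/2)$ together with the odd $i\in(p/4,p/3)$. So $D(1)=(2r+1)+(r+1)=r$. This contradicts Proposition \ref{P:relation}.

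Let $p\equiv1\pmod{24}$, and let $M\ge9$ be the least power of $3$ not dividing $p-1$. Since $3$ is a square modulo $p$, we have $D(4)=D(4M/3)$, that is,
\[
R(4)+R(6)=R(4M/3)+R(2M).
\]
When $2m\mid p-1$, each of the intervals above contains $(p-1)/2m$ fractions. Hence $R(4)=R(4M/3)=(p-1)/8$ and $R(6)=0$. It follows that $R(2M)=0$. But
\[
R(2M)=\sum_{l=M}^{2M}\Bigl\lfloor\frac{pl}{4M}\Bigr\rfloor=\sum_{l=M}^{2M}\Bigl\lfloor\frac l{4M}+\frac{dl}3\Bigr\rfloor,\qquad d=\frac{3(p-1)}{4M},
\]
where $d$ is even and prime to $3$. A term is odd exactly when $dl\equiv4\pmod6$, or when $dl\equiv2\pmod6$ and $l>4M/3$. There are $M/3+2M/9=5M/9$ such terms, an odd number. This contradiction proves Proposition \ref{P:odd}, and with it Theorems \ref{T:main} and \ref{T:mod4}.
\end{proof}

\end{document}
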